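\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\newcommand{\dg}{\mathrm{dg}^+}
\newcommand{\eps}{\varepsilon}

\title{Going Twice as Far From Degeneracy:\\ Thomass\'e's Conjecture for Large Out-Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{out-degeneracy} of a digraph is the largest $d$ such that some subdigraph has minimum out-degree $d$. A digraph of out-degeneracy $d$ has a directed path of length $d$, and in general no longer path is guaranteed. Thomass\'e conjectured that forbidding cycles of length two doubles this bound: every oriented graph of minimum out-degree $d$ should have a directed path of length $2d$. Cheng and Keevash obtained length $3d/2$.

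We prove the conjecture for all sufficiently large $d$, with no assumption on the in-degrees or on the number of vertices. Regular tournaments show that $2d$ is best possible. The result also locates the point where the longest path problem on oriented graphs becomes hard: the existence of a path of length $2d$ can be decided in polynomial time, while for length $2d+1$ the problem is NP-complete.
\end{abstract}

\section{Introduction}\label{sec:intro}

A basic link between degrees and long paths is the following result from 1959.

\begin{theorem}[Erd\H{o}s and Gallai~\cite{EG}]\label{thm:EG}
A connected graph with $n$ vertices and minimum degree $\delta$ has a path with at least $\min\{2\delta+1,n\}$ vertices.
\end{theorem}

Fomin, Golovach, Lokshtanov, Panolan, Saurabh and Zehavi~\cite{FGLPSZ} studied how far an algorithm can go beyond such bounds. An undirected graph of degeneracy $d$ has a path with $d+1$ vertices. They observed that asking for $d+2$ vertices is NP-complete. For connected graphs they showed that asking for $d+k$ vertices is fixed-parameter tractable in $k$, while asking for $(1+\eps)d$ vertices is NP-complete.

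Results of this kind start from the exact value of the guarantee. For \emph{oriented graphs}, that is, digraphs without loops and cycles of length two, this value is an open problem. Write $\delta^+(D)$ for the minimum out-degree of $D$, and define the \emph{out-degeneracy} by
\[
\dg(D)=\max\{\delta^+(H)\mid H\text{ is a subdigraph of }D\}.
\]
A greedy walk finds a directed path with $\dg(D)+1$ vertices. An oriented graph of minimum out-degree $\delta$ has at least $2\delta+1$ vertices, and Thomass\'e conjectured that this many vertices always lie on one path (see~\cite{CK,Sullivan}).

\begin{conjecture}[Thomass\'e]\label{conj}
Every oriented graph of minimum out-degree at least $\delta$ has a directed path with $2\delta+1$ vertices.
\end{conjecture}

Our main result settles the conjecture for all but finitely many values of $\delta$.

\begin{theorem}\label{thm:main}
There is a constant $\delta_0$ such that, for every integer $\delta\ge\delta_0$, every oriented graph of minimum out-degree at least $\delta$ has a directed path with $2\delta+1$ vertices.
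\end{theorem}

A regular tournament on $2\delta+1$ vertices attains the bound. Note that in Theorem~\ref{thm:main} the number of vertices may be arbitrarily large compared with $\delta$.

The out-degeneracy can be computed by repeatedly deleting a vertex of minimum out-degree, and paths with at most $2\delta_0$ vertices can be found by exhaustive search. This gives the following.

\begin{corollary}\label{cor}
It can be decided in polynomial time whether an oriented graph $D$ has a directed path with $2\dg(D)+1$ vertices.
\end{corollary}

We also show that asking for one more vertex is NP-complete. For strongly connected oriented graphs, asking for $(2+\eps)\dg(D)$ vertices is NP-complete.

\medskip\noindent\textbf{Related work.}
Jackson~\cite{Jackson} proved the conclusion of Conjecture~\ref{conj} in 1981 under the extra assumption that all in-degrees are at least $\delta$. That assumption allows one to work at both ends of a longest path. With out-degrees alone, the best earlier bound we know of is length $3\delta/2$, due to Cheng and Keevash~\cite{CK}.

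Thomass\'e proposed more generally that minimum out-degree $\delta$ and girth $g$ force a path of length $(g-1)\delta$, which would imply the Caccetta--H\"aggkvist conjecture. This was refuted by Bai and Manoussakis~\cite{BM} for even $g\ge4$ and by Cheng and Keevash~\cite{CK} for all $g\ge4$. Conjecture~\ref{conj} is the remaining case $g=3$. Cheng and Keevash also proved the lower bound $2\delta(1-1/g)$, which Theorem~\ref{thm:main} improves for every $g\ge 3$ when $\delta$ is large.

On the algorithmic side, Fomin, Golovach, Sagunov and Simonov~\cite{FGSS} extended the work of~\cite{FGLPSZ} to undirected paths and cycles above the bound $2\delta$. Czy\.zewska and Pilipczuk~\cite{CP} showed that finding directed cycles above the minimum degree is hard even in $2$-connected digraphs.

\subsection{Our approach}

Tournaments are not the only examples a proof has to respect. Take $\delta+1$ \emph{hubs}, give each hub $\delta$ private out-neighbors, and let each of these send arcs to all the other hubs. A longest path in this sparse oriented graph has $2\delta+3$ vertices.

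We treat both examples through \emph{systems of segments}, that is, families of disjoint paths which are later joined into one path. In a tournament the segments are single vertices. In the second example a segment consists of a hub and one of its out-neighbors. Joining segments through a dense core is the strategy used in~\cite{FGLPSZ} for undirected graphs. Our proof has three stages.

First we find the core. In a counterexample, we show that a longest cycle can be cut into segments so that the last vertex of each has $(1-o(1))\delta$ out-neighbors among the first vertices. If it cannot, we reroute the cycle through at least one new vertex without losing an old one. This stage already gives the bound $(2-o(1))\delta$.

Next we gain the missing vertices. We prove that, at minimum out-degree $\delta$, any system with more than $\delta$ segments and at most $2\delta$ vertices can be enlarged by one vertex while keeping its first vertices. This lemma is exact and holds for every $\delta$.

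Finally, we show that the arcs between segments form a robust outexpander. A theorem of K\"uhn, Osthus and Treglown~\cite{KOT} then joins the segments.

Two further ingredients have earlier sources. Lemma~\ref{lem:cycle} starts from the extremal path used by Cheng and Keevash~\cite{CK}. The rerouting in Lemma~\ref{lem:closed} is related to the merging of cycles along shifted walks by Kelly, K\"uhn and Osthus~\cite{KKO}.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects notation and known tools. Section~\ref{sec:segments} contains the structural lemmas, and Section~\ref{sec:final} derives Theorem~\ref{thm:main} from them. The hardness results are in Section~\ref{sec:hard}, and open problems are in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

All digraphs are finite. Paths and cycles are directed, and ``disjoint'' means vertex-disjoint. We write $u\to v$ if $uv$ is an arc, and $|P|$ for the number of vertices of a path or cycle $P$. For vertices $u,v$ of a cycle $C$, we denote by $u^+$ the successor of $u$ and by $uCv$ the path from $u$ to $v$ along $C$.

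A nonempty vertex set $X$ of an oriented graph spans at most $|X|(|X|-1)/2$ arcs. Hence, if $X\subseteq Y$, then
\begin{equation}\label{eq:oriented}
\text{some vertex of $X$ has at most $|Y|-\tfrac12(|X|+1)$ out-neighbors in $Y$.}
\end{equation}

A \emph{$\delta$-counterexample} is a strongly connected oriented graph with minimum out-degree at least $\delta$ and no path on $2\delta+1$ vertices. Every digraph has a strong component that no arc leaves. So it suffices to prove that there are no $\delta$-counterexamples for large $\delta$.

\begin{observation}\label{obs}
\emph{(a)} If the last vertex of a path $P$ has $j\ge1$ out-neighbors on $P$, then there is a cycle with more than $j$ vertices inside $V(P)$.

\emph{(b)} In a $\delta$-counterexample, two disjoint cycles have at most $2\delta$ vertices in total.
\end{observation}

For (a), close the cycle at the earliest of these out-neighbors. For (b), a shortest path from one cycle to the other extends to a path covering both.

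A vertex set $A$ is \emph{linked into} $B$ if there are $|A|$ disjoint paths from $A$ to $B$. We need a standard consequence of Menger's theorem.

\begin{proposition}\label{prop:menger}
For any vertex sets $A,B$ of a digraph, there is $B^*\subseteq B$ with $|B^*|\le|A|$ such that every subset of $A$ that is linked into $B$ is also linked into $B^*$.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be a largest family of disjoint paths from $A$ to $B$, and let $B^*$ be the set of their last vertices. By Menger's theorem, some set $Z$ consisting of one vertex from each path of $\mathcal Q$ meets all paths from $A$ to $B$.

Given disjoint paths from $A'\subseteq A$ to $B$, follow each to its first vertex in $Z$ and then continue along $\mathcal Q$. No vertex lies both strictly before $Z$ on one of the given paths and strictly after $Z$ on a path of $\mathcal Q$, since this would give a walk from $A$ to $B$ avoiding $Z$. So we obtain disjoint paths from $A'$ to $B^*$.
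\end{proof}

An $n$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if, for every vertex set $X$ with $\tau n<|X|<(1-\tau)n$, at least $|X|+\nu n$ vertices have at least $\nu n$ in-neighbors in $X$.

\begin{proposition}[K\"uhn, Osthus and Treglown~\cite{KOT}]\label{prop:KOT}
For every $\gamma>0$ there is $\tau>0$ such that the following holds for every $\nu\in(0,\tau]$ and all $n$ sufficiently large in terms of $\nu$. If an $n$-vertex robust $(\nu,\tau)$-outexpander has all in-degrees and out-degrees at least $\gamma n$, then it has a Hamiltonian cycle.
\end{proposition}

\section{Segments and rerouting}\label{sec:segments}

\begin{definition}[System of segments]
A \emph{system} $\Sigma$ in a digraph is a nonempty family of disjoint paths, called \emph{segments}. We write $V(\Sigma)$ for the set of its vertices, and $F(\Sigma)$ and $L(\Sigma)$ for the sets of first and last vertices of its segments. A segment is \emph{trivial}, \emph{short} or \emph{long} if it has one, two, or at least three vertices, respectively. A segment is \emph{free} if it is short and its first vertex has an out-neighbor outside $V(\Sigma)$.
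\end{definition}

Let $t(\Sigma)$ be the number of trivial segments, and let $e(\Sigma)$ be the total number of internal vertices of segments. Then
\begin{equation}\label{eq:size}
|V(\Sigma)|=2|F(\Sigma)|-t(\Sigma)+e(\Sigma).
\end{equation}

Our first system will be cut from a longest cycle. We begin by showing that this cycle has well over $\delta$ vertices.

\begin{lemma}\label{lem:cycle}
For $\delta\ge3$, every $\delta$-counterexample $D$ has a cycle with more than $4\delta/3$ vertices.
\end{lemma}

\begin{proof}
Let $P$ be a longest path. Its last vertex has all its out-neighbors on $P$, and the earliest of them closes a cycle $C$. Choose $P$ so that $|C|$ is maximum, and write $|C|=\delta+c$, where $c\ge1$. Suppose for a contradiction that $c\le\delta/3$.

Let $Q$ be the part of $P$ before $C$, so $|Q|\le\delta-c$. Since $D$ is strongly connected and has at least $2\delta+1$ vertices, some arc enters $C$ from outside. Hence $|P|>|C|$ and $Q$ is nonempty. Let $q$ be its last vertex.

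All out-neighbors of $q$ lie on $P$. Otherwise, extend $Q$ forwards as far as possible in $D-V(C)$. By Observation~\ref{obs}, the new last vertex has an out-neighbor on $C$, and going around $C$ gives a path longer than $P$. The vertex $q$ has at most $\max\{|Q|-2,0\}$ out-neighbors on $Q$. Therefore the set
\[
S=\{u\in V(C)\mid q\to u^+\}
\]
has at least $c+2$ elements.

Let $R$ be the set of vertices of $C$ with an out-neighbor outside $C$. Then
\begin{equation}\label{eq:nopath}
\text{no path with vertex set $V(C)$ starts at an out-neighbor of $q$ and ends in $R$.}
\end{equation}
Indeed, preceding such a path by $Q$ gives a longest path that either extends or closes a cycle larger than $C$. In particular, the paths $u^+Cu$ show that $S\cap R=\emptyset$. Applying~\eqref{eq:oriented} to $V(C)\setminus R\subseteq V(C)$ gives $|V(C)\setminus R|\le2c-1$. Consequently,
\begin{equation}\label{eq:RS}
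|R|\ge\delta-c+1>2c>|S|.
\end{equation}

For $u\in S$, at most $c$ vertices $v$ of $C$ satisfy $u\not\to v^+$. So there is $w\in S\setminus\{u\}$ with $u\to w^+$. Let $g(u)$ be the first such $w$ after $u$ along $C$, and put $I(u)=V(g(u)Cu)\setminus\{u\}$.

Fix $u\in S$ and let $w=g(u)$. For every $r\in I(u)\cap R$ we have $w\not\to r^+$, since otherwise the concatenation of
\[
u^+Cw,\qquad r^+Cu,\qquad w^+Cr
\]
would violate~\eqref{eq:nopath}. By the definition of $g(w)$, we also have $w\not\to v^+$ for every $v\in S\setminus(I(w)\cup\{w\})$. Thus $|I(u)\cap R|+|S|-1-|I(w)\cap S|\le c$, and so
\[
|I(u)\cap R|<|I(g(u))\cap S|.
\]
Sum this inequality over a periodic orbit of the map $g\colon S\to S$. Along the orbit, the intervals $I(u)$ fit end to end and close up, so they cover every vertex of $C$ the same positive number of times. We get $|R|<|S|$, contradicting~\eqref{eq:RS}.
\end{proof}

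The next lemma supplies the pattern along which a cycle will be rerouted.

\begin{lemma}\label{lem:pairs}
For every $\alpha\in(0,1)$, the following holds for all large $n$. Let $G$ be a digraph on $\{1,\dots,n\}$, with loops allowed, of minimum out-degree at least $\alpha n$. Then there are $r\ge2$ and vertices $a_i<b_i$, for $i\in\mathbb Z_r$, such that the intervals $[a_i,b_i]$ are pairwise disjoint and, for every $i$, all four arcs from $\{a_i,b_i\}$ to $\{a_{i+1},b_{i+1}\}$ are present.
\end{lemma}

\begin{proof}
Put $q=\lceil2/\alpha\rceil$, $\beta=q^{-2}$ and $b=2q^3$. Call a pair of vertices \emph{rich} if they have at least $\beta n$ common out-neighbors. Any $q$ vertices contain a rich pair, since otherwise the union of their out-neighborhoods would have size at least $q\alpha n-\binom q2\beta n>n$.

Split $\{1,\dots,n\}$ into blocks of $b$ consecutive vertices, ignoring a remainder of fewer than $b$. Let $X$ be a set of at least $\beta n$ vertices. The blocks that contain fewer than $q$ vertices of $X$ account for at most $qn/b=\beta n/2$ of them. So, for large $n$, at least $\beta n/(3b)$ blocks contain a rich pair inside $X$.

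In each block choose a rich pair, uniformly and independently at random. Fix a rich pair $p$ contained in a block. The probability that no pair chosen in another block lies in the common out-neighborhood of $p$ is at most
\[
(1-b^{-2})^{\beta n/(3b)-1}<n^{-2}.
\]
By the union bound, there is a choice in which every chosen pair sends all four arcs to another chosen pair. Following these pairs until one repeats proves the lemma.
\end{proof}

\begin{lemma}\label{lem:closed}
For every $\eps>0$ and all sufficiently large $\delta$, every $\delta$-counterexample $D$ has a system $\Sigma$ with $|V(\Sigma)|\le2\delta$ in which each vertex of $L(\Sigma)$ has at least $(1-\eps)\delta$ out-neighbors in $F(\Sigma)$.
\end{lemma}

\begin{proof}
We may assume $\eps\le1/6$. Let $C$ be a longest cycle. By Lemma~\ref{lem:cycle}, $4\delta/3<|C|\le2\delta$. For a vertex $y$ of $D$, put
\[
A(y)=\{v\in V(C)\mid y\to v^+\}.
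\]
If some nonempty $S\subseteq V(C)$ satisfies $|A(u)\cap S|\ge(1-\eps)\delta$ for all $u\in S$, then deleting from $C$ the arcs $uu^+$ with $u\in S$ gives the required system. We assume that there is no such $S$ and construct a longer cycle.

Call a vertex of $C$ an \emph{exit} if it has at least $\eps\delta/2$ out-neighbors outside $C$. Starting with the set $S$ of all non-exits of $C$, repeatedly remove a vertex $u$ with $|A(u)\cap S|<(1-\eps)\delta$. By assumption, this empties $S$. Every non-exit $u$ has $|A(u)|>(1-\eps/2)\delta$. So it has a set $A'(u)\subseteq A(u)$ of at least $\eps\delta/2$ vertices, each of which is an exit or was removed before $u$.

\smallskip\noindent\textbf{Returning from exits.}
Let $Y$ be the set of vertices outside $C$ with at least $\delta/4$ out-neighbors on $C$. Obtain $D'$ from $D$ by deleting all arcs whose head is on $C$. We claim that every set $E$ of at most $\eps\delta/2$ exits is linked into $Y$ in $D'$.

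If not, by Menger's theorem some set $Z$ with $|Z|<|E|$ meets all paths from $E$ to $Y$ in $D'$. Take $u\in E\setminus Z$. It has an out-neighbor outside $V(C)\cup Z$. From there, extend a path as far as possible in $D-(V(C)\cup Z)$. By Observation~\ref{obs}, its last vertex has fewer than $2\delta/3$ out-neighbors on this path. It has fewer than $\delta/12$ out-neighbors in $Z$, and all its other out-neighbors are on $C$. So it belongs to $Y$, a contradiction.

By Proposition~\ref{prop:menger}, there is a single set $Y^*\subseteq Y$ with $|Y^*|\le2\delta$ into which all these sets $E$ are linked.

\smallskip\noindent\textbf{An auxiliary digraph.}
Consider the sets $A'(u)$ for non-exits $u$ and the sets $A(y)$ for $y\in Y^*$. There are at most $4\delta$ of them, and each has size at least $\eps\delta/2$. Select each vertex of $C$ independently with probability $\eps/8$. By Chernoff's inequality, for large $\delta$ some outcome $U$ has at most $\eps\delta/2$ vertices and meets each of these sets in at least $\eps^2\delta/32$ vertices.

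Fix disjoint paths in $D'$ from the exits in $U$ to $Y^*$. For an exit $u\in U$, let $f(u)$ be the last vertex of its path. For a non-exit $u\in U$, put $f(u)=u$. Define a digraph $G$ on $U$ by giving an exit $u$ the out-neighborhood $A(f(u))\cap U$, and a non-exit $u$ the out-neighborhood $A'(u)\cap U$. Then:
\begin{itemize}
\item if $uv$ is an arc of $G$, then $f(u)\to v^+$ in $D$;
\item every cycle of $G$ contains an exit, because arcs between non-exits point to vertices removed earlier;
\item $|U|\ge\eps^2\delta/32$ and $\delta^+(G)\ge\eps|U|/16$.
\end{itemize}
Number $U$ in order along $C$, starting anywhere, and take pairs $a_i,b_i$, for $i\in\mathbb Z_r$, from Lemma~\ref{lem:pairs}. The vertices $a_i$ form a cycle of $G$, so one of them is an exit.

\smallskip\noindent\textbf{Rerouting.}
Delete from $C$ the $2r$ arcs leaving the vertices $a_i$ and $b_i$. Extend every resulting path that ends at an exit $u$ by the fixed path from $u$ to $f(u)$. We obtain $2r$ disjoint paths that cover $V(C)$ and at least one further vertex.

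Form a directed multigraph on $\mathbb Z_r$ with one arc for each of these paths. A path that starts at $a_j^+$ or $b_j^+$ and ends at $f(a_i)$ or $f(b_i)$ becomes an arc from $j$ to $i+1$. Every node has in-degree and out-degree two. Since the intervals $[a_i,b_i]$ are disjoint, the path starting at $a_i^+$ ends at $f(b_i)$. So there is an arc from $i$ to $i+1$ for every $i$, and the multigraph has an Euler tour.

In $D$, both $f(a_i)$ and $f(b_i)$ send arcs to both $a_{i+1}^+$ and $b_{i+1}^+$. Hence the paths can be concatenated in the order of the tour. The result is a cycle longer than $C$, a contradiction.
\end{proof}

The last lemma of this section is responsible for the exact bound.

\begin{lemma}\label{lem:augment}
Let $D$ be an oriented graph with $\delta^+(D)\ge\delta$, and let $\Sigma$ be a system with at least $\delta+1$ segments and at most $2\delta$ vertices. Then there is a system $\Sigma'$ such that
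\begin{itemize}
\item[(i)] $F(\Sigma')=F(\Sigma)$, and $V(\Sigma')$ consists of $V(\Sigma)$ and one new vertex;
\item[(ii)] every trivial segment of $\Sigma'$ is a trivial segment of $\Sigma$;
\item[(iii)] all but at most one of the free segments of $\Sigma$ are segments of $\Sigma'$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $V=V(\Sigma)$ and $F=F(\Sigma)$, and call the free segments of $\Sigma$ \emph{protected}. A \emph{candidate} is a system with vertex set $V$ and first vertices $F$ that contains all protected segments and whose trivial segments are all trivial segments of $\Sigma$.

We modify systems by \emph{exchanges}. Suppose that $z$ is the last vertex of a segment, $x$ is a non-first vertex of another segment, and $z\to x$. Add the arc $zx$ and delete the old arc entering $x$. This gives a system with the same vertices and first vertices, in which the old predecessor of $x$ replaces $z$ as a last vertex.

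Given a candidate, we \emph{mark} vertices one at a time, for as long as possible, by the following rule.
\begin{quote}
The vertex $x_i$ of a segment $x_1\dots x_\ell$ may be marked if $x_1,\dots,x_{i-1}$ are marked and each of $x_2,\dots,x_{\min\{i+1,\ell\}}$ has a marked in-neighbor.
\end{quote}
In particular, the vertex of a trivial segment can always be marked. The final set of marked vertices does not depend on the order of marking. Call a segment \emph{active} if its first vertex gets marked, and call $i$ the \emph{position} of $x_i$.

Choose a candidate that minimizes the sum of $|P|^2$ over its segments $P$ and, subject to this, maximizes the number of active long segments. From now on $\Sigma$ denotes this candidate. It suffices to prove (i) and (ii) for it, and (iii) for the protected segments. Fix an order of marking.

\begin{claim}\label{cl:realize}
For every marked vertex $u$ there is a system $\Sigma_u$ with vertex set $V$ and first vertices $F$ such that $u\in L(\Sigma_u)\subseteq L(\Sigma)\cup\{u\}$. Moreover, every arc of $\Sigma_u$ not in $\Sigma$ leaves a vertex marked before $u$, and every arc of $\Sigma$ not in $\Sigma_u$ leaves $u$ or a vertex marked before $u$.
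\end{claim}

We use induction along the order of marking. If $u\in L(\Sigma)$, take $\Sigma_u=\Sigma$. Otherwise let $x$ be the successor of $u$ in $\Sigma$, and let $v$ be the in-neighbor of $x$ that was marked first. Then $v$ was marked before $u$, so the arc $ux$ belongs to $\Sigma_v$. It is enough to show that $x$ is not on the segment of $\Sigma_v$ ending at $v$, because then the exchange along $vx$ gives $\Sigma_u$.

Trace that segment backwards from $v$. Each step either follows an arc of $\Sigma$ backwards or arrives at a vertex marked before $v$. So every vertex on it equals, or precedes on its segment of $\Sigma$, a vertex marked no later than $v$. By the marking rule, every such vertex lies in $F$ or has an in-neighbor marked before $v$. Neither holds for $x$. This proves the claim.

\smallskip\noindent\textbf{Case 1: some marked vertex has an out-neighbor outside $V$.}
Let $u$ be the first such vertex to be marked, and append an outside out-neighbor to $u$ in $\Sigma_u$. Then (i) holds. No vertex of $V$ has become a new last vertex, so (ii) holds. The first vertex of a protected segment has an out-neighbor outside $V$, and its second vertex cannot be marked before its first. So a protected segment that does not start at $u$ contains neither $u$ nor a vertex marked before $u$, and it remains intact. This gives (iii).

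\smallskip\noindent\textbf{Case 2: all out-neighbors of marked vertices lie in $V$.}
We show that this case is impossible. Note that no protected segment is active.

Call a segment \emph{reachable} if it is trivial or, recursively, if its second vertex is an out-neighbor of the first vertex of a reachable segment. Reachable segments are active. The choice of $\Sigma$ has three consequences. In their proofs only active or long segments are changed, so the protected segments are preserved.

\smallskip
\emph{(a) The first vertex of a reachable segment has no out-neighbor at position $p\ge3$.}
Let $P_0,\dots,P_k$ be distinct segments witnessing that $P_k$ is reachable, with $P_0$ trivial. For $i=1,\dots,k$ in turn, exchange along the arc from the first vertex of $P_{i-1}$ to the second vertex of $P_i$. This preserves all positions and the multiset of segment sizes, and it leaves the first vertex of $P_k$ as a trivial segment. An exchange from this vertex to position $p\ge3$ would replace sizes $1,\ell$ by $\ell-p+2,\,p-1$. Both new sizes are at least two, so we would get a candidate with a smaller sum of squares.

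\smallskip
\emph{(b) The last vertex of an active short segment has no out-neighbor at position $p\ge4$.}
An exchange would replace sizes $2,\ell$ by $\ell-p+3,\,p-1$. Both new sizes are at least three, so the sum of squares would decrease.

\smallskip
\emph{(c) The third vertex $x$ of an inactive long segment has at most one in-neighbor among the last vertices of active short segments.}
Suppose that it has two, $s'$ and $s$, with $s'$ marked first. The exchange along $sx$ gives a candidate with the same segment sizes. The old marking sequence is still valid in this candidate: the inactive segment had no marked vertices, and the only new requirement is that $x$ have a marked in-neighbor when $s$ is marked, which $s'$ provides. So the number of active long segments increases, a contradiction.

\smallskip
Write $t=t(\Sigma)$ and $e=e(\Sigma)$, and let $j$ be the number of nontrivial reachable segments. Since $|F|\ge\delta+1$ and $|V|\le2\delta$, equation~\eqref{eq:size} gives $t\ge e+2$. By (a), the first vertices of the $t+j$ reachable segments have all their out-neighbors in $F$ or among the $j$ second vertices of reachable segments. So~\eqref{eq:oriented} and~\eqref{eq:size} give
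\[
2\delta\le2|F|+2j-(t+j+1)=|V|-e+j-1,
\]
and therefore $j\ge e+1$.

Call a marked vertex \emph{special} if it is the first vertex of a reachable segment or the last vertex of an active short segment. Count special vertices with weight $1$ and other marked vertices with weight $-1$. A trivial segment contributes $1$. A short segment contributes $2$ if it is reachable and $0$ otherwise. A long segment with $\ell$ vertices contributes at least $2-\ell$ if it is reachable and at least $-\ell$ otherwise. Since $\ell\le3(\ell-2)$ for $\ell\ge3$, the total is at least
\[
t+2j-3e\ge4.
\]
Thus, if $w$ is the number of marked vertices, at most $w/2-2$ of them are not special. By (a)--(c), a vertex at position at least four, or at position three of an inactive segment, has at most one special in-neighbor. Such a vertex therefore has at most $w/2$ marked in-neighbors.

We now count the arcs leaving marked vertices. At most $w(w-1)/2$ of them end at marked vertices. Consider a segment $x_1\dots x_\ell$ that is not entirely marked, and let $p\ge2$ be the least index such that $x_p$ has no marked in-neighbor. Its unmarked vertices are $x_{p-1},\dots,x_\ell$. The vertex $x_{p-1}$ has at most $w$ marked in-neighbors, and $x_p$ has none. Each later vertex has at most $w/2$ by the previous paragraph, because $p=2$ means that the segment is inactive. So unmarked vertices of $V$ have on average at most $w/2$ marked in-neighbors, and
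\[
\delta w\le\frac{w(w-1)}2+\frac w2\,(|V|-w)=\frac w2\,(|V|-1).
\]
Since $w\ge t>0$, this gives $|V|\ge2\delta+1$, a contradiction.
\end{proof}

\section{Putting it together: proof of Theorem~\ref{thm:main}}\label{sec:final}

Suppose that $\delta$-counterexamples $D$ exist for an infinite sequence of values of $\delta$. All asymptotic notation refers to this sequence, and $\delta$ is assumed large.

Applying Lemma~\ref{lem:closed} with $\eps$ tending to zero slowly, we get a system $\Sigma_0$ on at most $2\delta$ vertices in which every last vertex has at least $\delta-o(\delta)$ out-neighbors among the first vertices. Put
\[
T=F(\Sigma_0),\qquad S=L(\Sigma_0),\qquad I=S\cap T,\qquad m=|S|=|T|.
\]
The set $I$ consists of the trivial segments. We have $m-|I|/2\ge\delta-o(\delta)$: this is immediate if $I=\emptyset$ and follows from~\eqref{eq:oriented} otherwise. Comparing with~\eqref{eq:size} yields
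\begin{equation}\label{eq:structure}
m=\delta+|I|/2+o(\delta),\qquad e(\Sigma_0)=o(\delta),\qquad |V(\Sigma_0)|=2\delta-o(\delta).
\end{equation}
Passing to a subsequence, assume that $|I|/\delta$ converges to some $\iota\in[0,2]$. Put $\eta=1/2$ if $\iota=0$, and $\eta=\iota/4$ otherwise.

\begin{claim}\label{cl:dense}
\emph{(i)} All but $o(\delta)$ vertices of $T$ have at least $\eta\delta$ in-neighbors in $S$.

\emph{(ii)} Along no subsequence are there sets $X\subseteq S$ and $Y\subseteq T$, both of size $\Omega(\delta)$, with $|X|+|Y|\ge m-o(\delta)$ and only $o(\delta^2)$ arcs from $X$ to $Y$.
\end{claim}

\begin{proof}
If $\iota=0$, then every vertex of $S$ sends arcs to all but $o(\delta)$ vertices of $T$, and both statements follow.

Let $\iota>0$. By~\eqref{eq:structure}, at least $|I|^2/2+|I|(m-|I|)-o(\delta^2)$ arcs go from $I$ to $T$. So all but $o(\delta^2)$ pairs in $I$ are adjacent, and all but $o(\delta^2)$ possible arcs from $I$ to $T\setminus I$ are present. Every vertex of $I$ has at least $|I|/2-o(\delta)$ out-neighbors in $I$, while the average is at most $|I|/2$. Hence all but $o(\delta)$ vertices of $I$ have out-degree and in-degree $|I|/2+o(\delta)$ inside $I$. This proves (i).

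Suppose that $X$ and $Y$ are as in (ii), and put $X'=X\cap I$. Some vertex of $X$ has $o(\delta)$ out-neighbors in $Y$, so $|Y|\le m-\delta+o(\delta)$. Also
\[
|X'|+|Y|\ge|X|-(m-|I|)+|Y|\ge|I|-o(\delta).
\]
It follows that $|X'|\ge|I|/2-o(\delta)=\Omega(\delta)$. Almost all arcs from $X'$ to $T\setminus I$ are present, so $|Y\setminus I|=o(\delta)$. The set $X'\cap Y$ spans $o(\delta^2)$ arcs, so it has size $o(\delta)$. Thus $X'$ and $Y$ partition $I$ up to $o(\delta)$ vertices. The vertices of $X'$ then have on average at most $|X'|/2+o(\delta)=|I|/2-\Omega(\delta)$ out-neighbors in $I$, a contradiction.
\end{proof}

Let $H$ be the set of vertices of $T$ with at least $\eta\delta$ in-neighbors in $S$. Call a vertex \emph{bad} if it has fewer than $\eta\delta$ out-neighbors in $T$. No vertex of $S$ is bad.

\begin{claim}\label{cl:join}
Let $\Sigma$ be a system such that $F(\Sigma)\subseteq H$, the sets $F(\Sigma)$ and $L(\Sigma)$ differ from $T$ and $S$, respectively, in $o(\delta)$ vertices, and at most one vertex of $L(\Sigma)$ is bad. Then $D$ has a path with vertex set $V(\Sigma)$.
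\end{claim}

\begin{proof}
Form a digraph $G$ whose vertices are the segments, with an arc from $P$ to $P'\ne P$ when the last vertex of $P$ sends an arc to the first vertex of $P'$. If a segment ends at a bad vertex, also add arcs from it to all other segments. Then $G$ has $n=m+o(\delta)\le3\delta$ vertices, and all its in-degrees and out-degrees are at least $\eta\delta-o(\delta)\ge\eta n/4$. Take $\tau$ from Proposition~\ref{prop:KOT} with $\gamma=\eta/4$.

We show that, for some fixed $\nu\in(0,\tau]$, the digraph $G$ is a robust $(\nu,\tau)$-outexpander for all large $\delta$. Otherwise there is a subsequence along which the definition fails with $\nu\to0$. Let $\mathcal X$ be a set of segments witnessing the failure, and let $\mathcal Y$ be the set of segments with fewer than $\nu n$ in-neighbors in $\mathcal X$. Both sets have size $\Omega(\delta)$, their sizes sum to more than $n-\nu n$, and at most $\nu n^2$ arcs go from $\mathcal X$ to $\mathcal Y$. The last vertices of $\mathcal X$ that lie in $S$ and the first vertices of $\mathcal Y$ then contradict Claim~\ref{cl:dense}(ii).

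So $G$ has a Hamiltonian cycle. Concatenate the segments along it, ending with the segment whose last vertex is bad if there is one.
\end{proof}

It remains to build a system as in Claim~\ref{cl:join} with at least $2\delta+1$ vertices. Let $\Sigma_1$ consist of the segments of $\Sigma_0$ that start in $H$. By Claim~\ref{cl:dense}(i) and~\eqref{eq:structure}, only $o(\delta)$ vertices are discarded.

When $\iota=0$, we need the following fact.
\begin{equation}\label{eq:outside}
\parbox{0.84\textwidth}{If $\iota=0$, $V\supseteq V(\Sigma_1)$ and $|V|\le2\delta+o(\delta)$, then only $o(\delta)$ vertices of $H$ have all their out-neighbors in $V$.}
\end{equation}
To see this, let $X$ be the set of these vertices. Almost all arcs from $S$ to $T$ are present, so only $o(\delta^2)$ arcs go from $T$ to $S$. Also $|V\setminus(S\cup T)|=o(\delta)$. Hence
\[
\delta|X|\le|X|^2/2+|X|(m-|X|)+o(\delta^2).
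\]
As $m=\delta+o(\delta)$, we get $|X|=o(\delta)$. The bound is uniform over all sets $V$ within a given size bound.

We also use the following operation on a system $\Sigma$, called \emph{advancing} a last vertex $z$. If $z$ has an out-neighbor outside $V(\Sigma)$, append it to $z$. Alternatively, if $z\to s$ for some free segment $hs$, move $s$ behind $z$ and append to $h$ an out-neighbor outside $V(\Sigma)$. In both cases the first vertices are unchanged, and one new vertex is added, which replaces $z$ in $L(\Sigma)$.

\begin{claim}\label{cl:grow}
There is a system $\Sigma_2$ with $F(\Sigma_2)=H$, $V(\Sigma_2)\supseteq V(\Sigma_1)$ and $|V(\Sigma_2)|=2\delta+1$ that has only $o(\delta)$ trivial segments outside $I$.
\end{claim}

\begin{proof}
If $\iota>0$, then $|H|\ge\delta+1$ by~\eqref{eq:structure}, and we apply Lemma~\ref{lem:augment} repeatedly to $\Sigma_1$.

Let $\iota=0$. Put $k=\max\{0,\delta+1-|H|\}=o(\delta)$, and let $\mu=o(\delta)$ be the bound from~\eqref{eq:outside} for sets of at most $2\delta$ vertices. Starting from $\Sigma_1$, we add one vertex at a time. We keep $H$ as the set of first vertices and keep the number of trivial segments at most $\max\{|I|,\mu+k\}=o(\delta)$.

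Let $\Sigma$ be the current system, with at most $2\delta$ vertices. If some last vertex can be advanced, we advance it. Assume that none can. Then $t(\Sigma)\le\mu$, and $e(\Sigma)=o(\delta)$ by~\eqref{eq:size}. Together with~\eqref{eq:outside}, this shows that all but $o(\delta)$ segments are free. Let $W$ be the set of non-first vertices of the non-free segments, so $|W|=o(\delta)$.

The last vertex of a free segment cannot be advanced, so all its out-neighbors are in $H\cup W$. It sends no arc to its own predecessor, so at least $k$ of its out-neighbors lie in $W$. We can therefore choose distinct $x_1,\dots,x_k\in W$ and assign to each $x_i$ two free segments whose last vertices send arcs to $x_i$, using no segment twice. Indeed, while fewer than $k$ vertices have been chosen, each of the $\delta-o(\delta)$ unassigned free segments has such an arc to an unchosen vertex of $W$, and two of these arcs have the same head.

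Delete from $\Sigma$ the arcs entering $x_1,\dots,x_k$. The resulting system has at least $\delta+1$ segments, and at most $\mu+k$ of its trivial segments lie in $H$. Apply Lemma~\ref{lem:augment} to it. By part (iii), for each $i$ one of the two segments assigned to $x_i$ is intact. Join that segment to the segment starting at $x_i$. We obtain a system with first vertices $H$, with one more vertex than $\Sigma$, and with at most $\mu+k$ trivial segments.
\end{proof}

By~\eqref{eq:size} and~\eqref{eq:structure},
\[
0\le e(\Sigma_2)=t(\Sigma_2)-|I|+o(\delta).
\]
With Claim~\ref{cl:grow}, this shows that $e(\Sigma_2)=o(\delta)$ and that the set of trivial segments of $\Sigma_2$ differs from $I$ in $o(\delta)$ vertices. The other last vertices of $\Sigma_2$ are all but $e(\Sigma_2)$ vertices of $V(\Sigma_2)\setminus H$, and this set differs from $S\setminus I$ in $o(\delta)$ vertices. So $L(\Sigma_2)$ differs from $S$ in $o(\delta)$ vertices. In particular, the segments of $\Sigma_2$ that end at bad vertices have $\lambda=o(\delta)$ vertices in total.

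We repair these segments by at most $\lambda$ advances. First we check that, throughout this process, any bad last vertex $z$ can be advanced. It has more than $(1-\eta)\delta$ out-neighbors outside $T$.
\begin{itemize}
\item If $\iota>0$, the current system has $(1-\iota/2)\delta+o(\delta)<(1-\eta)\delta$ vertices outside $T$. So $z$ has an out-neighbor outside the system.
\item If $\iota=0$, then by~\eqref{eq:size} and~\eqref{eq:outside} all but $o(\delta)$ vertices of the system outside $T$ are last vertices of free segments. So $z$ has an out-neighbor of this kind or an out-neighbor outside the system.
\end{itemize}

Now advance a bad last vertex. If its replacement is bad, advance the replacement, and so on. Once the replacement is not bad, turn to another bad last vertex. Stop when no bad last vertex remains or when $\lambda$ advances have been made. In the latter case, discard the segments whose original bad last vertex was never advanced. These segments have not changed, so at most $\lambda$ vertices are lost.

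In either case, we obtain a system with at least $2\delta+1$ vertices and at most one bad last vertex. Its first vertices lie in $H$, and its sets of first and last vertices differ from $T$ and $S$ in $o(\delta)$ vertices. By Claim~\ref{cl:join}, $D$ has a path with at least $2\delta+1$ vertices. This contradiction proves Theorem~\ref{thm:main}. \qed

\section{Hardness above twice the out-degeneracy}\label{sec:hard}

We complement Corollary~\ref{cor} with two reductions in the spirit of those in~\cite{FGLPSZ}.

\begin{proposition}
It is NP-complete to decide whether an oriented graph $D$ has a path with $2\dg(D)+2$ vertices. For every rational $\eps\in(0,1)$, it is NP-complete to decide whether a strongly connected oriented graph $D$ has a path with at least $(2+\eps)\dg(D)$ vertices.
\end{proposition}

\begin{proof}
Both problems are in NP. \textsc{Directed Hamiltonian Path} is NP-complete~\cite{GJ}, and it remains so on oriented graphs of even order: replace each vertex $v$ by a path $v_1v_2v_3v_4$ and each arc $uv$ by $u_4v_1$. Let $G$ be such an instance with $n$ vertices. Let $R_d$ be the regular tournament on $\mathbb Z_{2d+1}$ with arcs from $i$ to $i+1,\dots,i+d$.

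For the first statement, let $D$ be the disjoint union of $G$ and $R_d$, where $n=2d+2$. Then $\dg(D)=d$ by~\eqref{eq:oriented}, and a path with $2d+2$ vertices in $D$ is a Hamiltonian path of $G$.

For the second, put $d=\lfloor2n/\eps\rfloor+1$ and take $R_d$ together with two disjoint copies of $G$. Add arcs from $0$ to all vertices of the copies, and from all vertices of the copies to all vertices of $R_d-0$. The resulting oriented graph $D$ is strongly connected. It has $\dg(D)=d$ and exactly $2d+1+2n=\lceil(2+\eps)d\rceil$ vertices, so the question is whether it has a Hamiltonian path.

If $G$ has a Hamiltonian path, traverse the first copy, then $1,2,\dots,2d,0$, and then the second copy. Conversely, in a Hamiltonian path of $D$, every maximal subpath inside a copy either begins the path or follows $0$. So there are at most two such subpaths, and each spans a copy of $G$.
\end{proof}

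\section{Conclusion}\label{sec:concl}

We proved Thomass\'e's conjecture for $\delta\ge\delta_0$. The proof gives no explicit $\delta_0$ and leaves smaller values of $\delta$ unresolved. Lemmas~\ref{lem:cycle} and~\ref{lem:augment} do not need $\delta$ to be large, so one route to the full conjecture is to find exact substitutes for Lemma~\ref{lem:closed} and for the joining of segments.

With the guarantee known for large out-degeneracy, the question of~\cite{FGLPSZ} can be posed for oriented graphs. Given a strongly connected oriented graph $D$, is deciding whether it has a path with $2\dg(D)+k$ vertices fixed-parameter tractable in $k$?

Finally, Cheng and Keevash~\cite{CK} asked whether minimum out-degree $\delta$ and girth $g$ force a path of length $\Omega(g\delta)$. The rerouting in Lemma~\ref{lem:closed} works for any cycle of length $O(\delta)$. However, our proof that paths from the exits return to the cycle uses the upper bound $2\delta$, and a new argument would be needed there.

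\end{document}
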